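\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{Temperature chaos for directed polymers\\ on rectangular lattices and hierarchical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove temperature chaos for the directed polymer in a random environment on $\Z^{1+d}$ in every dimension $d\geq 1$: two polymers sampled in the same environment at distinct fixed temperatures spend a vanishing fraction of their time near each other. One of the temperatures may be zero. The disorder can have any law with an exponential moment and an almost everywhere continuous density. On diamond hierarchical graphs with Gaussian disorder we also locate the onset of chaos at the scale predicted by Fisher and Huse, and we show that in the marginally relevant case chaos already occurs between two temperatures in the critical weak-disorder window. The main tool is a div--curl inequality, in which convexity of the free energy in the disorder gives a sign to the only long-range term of a variance computation.
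\end{abstract}

\section{Introduction}

Disorder that is \textit{relevant} changes the large-scale behavior of a system however weakly it is coupled. For a directed polymer the change takes the form of \textit{localization}: the path gathers in narrow corridors selected by the environment. Weak-disorder limits describe the scale at which this begins. In the marginally relevant case, Clark~\cite{Clark} constructed such a limit on diamond hierarchical graphs, and Caravenna, Sun, and Zygouras~\cite{CSZ} later did so on $\Z^{1+2}$. Each limit is a one-parameter family of laws that runs from weak to strong disorder as the temperature crosses a \textit{critical window}.

These theorems treat one temperature at a time, so they do not say whether the corridors are a feature of the environment alone. Fisher and Huse~\cite{FH} predicted in 1991 that they are not. An arbitrarily small change of temperature, with the environment held fixed, should move a long polymer to a different corridor. This is called \textit{temperature chaos}. It is a basic prediction of the scaling theory of finite-dimensional glassy phases~\cite{BM}, and it fails in the simplest mean-field models.

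We prove this prediction on $\Z^{1+d}$ for all $d$, without exact solvability and without assumptions on critical exponents. On the diamond graphs we obtain finer results, including chaos within Clark's critical window.

\section{The lattice model and the main result}\label{SecMain}

\subsection{Gibbs measures in a common environment}

Let $\{\omega_x\}_{x\in\Z^{1+d}}$ be i.i.d. We assume throughout that
\begin{equation}\label{Assump}
\E[\omega]=0,\qquad \E\big[e^{t|\omega|}\big]<\infty\ \text{ for some } t>0,\qquad \omega \text{ has a lower semicontinuous density.}
\end{equation}
Every a.e.\ continuous density has a lower semicontinuous version. The support of $\omega$ may be bounded.

A \textit{path} is a nearest-neighbor sequence $p=(p_0,\ldots,p_n)$ in $\Z^d$ with $p_0=0$, and its energy is $H(p):=\sum_{j=1}^n\omega_{(j,p_j)}$. For $\beta\in(0,\infty)$, the free energy and the Gibbs measure are
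\[
G_n(\beta):=\frac1\beta\log\sum_p e^{\beta H(p)}\qquad\text{and}\qquad \mu_\beta(p):=e^{\beta(H(p)-G_n(\beta))}.
\]
At zero temperature, $G_n(\infty):=\max_pH(p)$ and $\mu_\infty$ is the point mass at the a.s.\ unique maximizer. We write $\sigma_n(\beta)$ for the standard deviation of $G_n(\beta)$, and $\langle\cdot\rangle_\beta$, $\langle\cdot\rangle_{\beta,\beta'}$ for averages under $\mu_\beta$, $\mu_\beta\otimes\mu_{\beta'}$. For two paths, define
\[
N_n^R(p,q):=\#\big\{1\leq j\leq n\,:\,|p_j-q_j|_1\leq R\big\}.
\]
Thus $N_n^0$ is the usual overlap.

\subsection{The overlap at a single temperature}

For standard Gaussian disorder, integration by parts gives $\E\langle H\rangle_\beta=\beta\big(n-\E\langle N^0_n\rangle_{\beta,\beta}\big)$. The left side is at most $\E[\max_pH(p)]\leq n\sqrt{2\log 2d}$, so
\begin{equation}\label{SameTemp}
\frac1n\E\langle N_n^0\rangle_{\beta,\beta}\,\geq\,1-\frac{\sqrt{2\log 2d}}{\beta}.
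\end{equation}
Two samples at the same low temperature therefore share most of their sites. See~\cite{BC,Comets} for much more on localization.

\subsection{The overlap at two temperatures}

\begin{theorem}[Temperature chaos]\label{ThmMain}
Let $d\geq1$ and assume~(\ref{Assump}). For all $0<\beta<\beta'\leq\infty$ and $R\geq 0$,
\[
\lim_{n\to\infty}\frac1n\E\langle N_n^R\rangle_{\beta,\beta'}=0.
\]
\end{theorem}

\begin{remark}
By~(\ref{SameTemp}), the limiting overlap is discontinuous across the diagonal $\beta=\beta'$ at low temperature. The case $\beta'=\infty$ says that at any positive temperature, however low, the polymer follows the ground state for only $o(n)$ steps.
\end{remark}

For the standard disorder laws, the proof converts any bound on the fluctuations into a rate.

\begin{theorem}[Rate of chaos]\label{ThmRate}
Suppose that, up to centering, $\omega$ is Gaussian, uniform, exponential, or minus the logarithm of a gamma variable. Fix $0<\beta<\beta'\leq\infty$ and put $x_n:=(1+\sigma_n(\beta'))/\sqrt n$. There is a $C$ such that, for all $n$,
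\[
\frac1n\E\langle N_n^{R_n}\rangle_{\beta,\beta'}\leq C\,x_n^{1/(16d+16)}\qquad\text{for}\qquad R_n:=x_n^{-1/(2d)}.
\]
If $\beta'<\infty$, the same holds with $\sigma_n(\beta)$ in place of $\sigma_n(\beta')$.
\end{theorem}

\begin{remark}
For the log-gamma polymer in $d=1$, Sepp\"al\"ainen's free-endpoint estimate~\cite{Sepp} implies that $\E|G_n(1)-\E G_n(1)|=O(n^{1/3})$. Interpolating with Lemma~\ref{LemConc} gives $\sigma_n(1)=O(n^{4/9}\log n)$. Hence, for some $c>0$, the log-gamma polymer is within distance $n^c$ of the polymer at any other finite $\beta$ for only $O(n^{1-c})$ steps on average.
\end{remark}

\section{Finer theorems on the diamond graphs}\label{SecDiamond}

Fix $b,s\geq2$. The graph $D_0$ is a single edge, and $D_{n+1}$ is obtained from $D_n$ by replacing each edge with a \textit{cell} of $b$ parallel branches of $s$ edges each. The set $\Gamma_n$ of directed paths crossing $D_n$ has at most $b^{s^n}$ elements, each of length $s^n$. Let $O(p,q)$ be the number of edges common to $p$ and $q$. Given i.i.d.\ edge variables $\omega_e$, we define $H$, $G_n$, $\mu_\beta$, and $\sigma_n$ as before.

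Fisher and Huse argued that a change $\delta$ of temperature perturbs a corridor of length $L$ by about $\delta\sqrt L$, so that chaos sets in when this exceeds the fluctuations of the free energy. The next theorem confirms this scale.

\begin{theorem}[Onset of chaos]\label{ThmOnset}
Let the disorder be standard Gaussian and $J\subset(0,\infty)$ be a compact interval. Define $\delta_n(\beta):=\sigma_n(\beta)/s^{n/2}$. Then $\delta_n(\beta)\to0$, and there is a $C$ such that, for all $n\geq 1$ and distinct $\beta,\beta'\in J$,
\[
\textup{(i)}\ \ \frac{\sd\big(G_n(\beta')-G_n(\beta)\big)}{\sigma_n(\beta)}\leq C\,\frac{|\beta'-\beta|}{\delta_n(\beta)},
\qquad\quad
\textup{(ii)}\ \ \frac{\E\langle O\rangle_{\beta,\beta'}}{s^n}\leq C\,\frac{\delta_n(\beta)}{|\beta'-\beta|}.
\]
\end{theorem}

Below the scale $\delta_n$, the correlation of the two free energies thus tends to one. Above it, the overlap fraction tends to zero.

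The following theorem compares two arbitrary weightings. Let $(X_e,X'_e)$ be i.i.d.\ copies of a pair $(X,X')$, and let $\mu(p)\propto\exp\sum_{e\in p}X_e$ and $\mu'(p)\propto\exp\sum_{e\in p}X'_e$. Call $X$ \textit{admissible} if $\E[X^4+e^{2X}]<\infty$ and its law is equivalent to Lebesgue measure on a possibly unbounded interval.

\begin{theorem}[Identical or chaotic]\label{ThmPair}
Let $X$ and $X'$ be admissible. Either $X-X'$ is a.s.\ constant, so that $\mu=\mu'$, or for each $\epsilon\in(0,1)$ there is a $c>0$ such that, for all $n$,
\[
\E\big[\mu\otimes\mu'(O\geq\epsilon s^n)\big]\leq2e^{-cs^n}.
\]
\end{theorem}

Now take the marginal case $b=s$ with standard Gaussian disorder. The critical window is parametrized by $r\in\R$ through
\[
\beta_{n,r}:=\frac{\kappa}{\sqrt n}+\frac{\kappa\eta\log n+\kappa r-\kappa^3/2}{2n^{3/2}},\qquad \kappa^2:=\frac2{b-1},\qquad\eta:=\frac{b+1}{3(b-1)}.
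\]
Let $W_n(\beta)$ be the partition function on $D_n$ divided by its mean. Clark~\cite[Theorem 2.7]{Clark} proved that $W_n(\beta_{n,r})$ converges in law to a variable $\mathbf W_r$ with the following properties.
\begin{enumerate}[(I)]
\item $\mathbf W_r$ has mean one and a finite variance that is strictly increasing in $r$.
\item $\sqrt{-r}\,(\mathbf W_r-1)$ converges in law to $\mathcal N(0,\kappa^2)$ as $r\to-\infty$.
\item $\mathbf W_{r+1}\stackrel d=\frac1b\sum_{i=1}^b\prod_{j=1}^b\mathbf W_r^{(i,j)}$ for independent copies $\mathbf W_r^{(i,j)}$ of $\mathbf W_r$.
\end{enumerate}
For $p\in\Gamma_{n+m}$, let $[p]\in\Gamma_m$ be its coarse-graining, which records the copies of $D_n$ that $p$ crosses.

\begin{theorem}[Chaos in the critical window]\label{ThmWindow}
Let $b=s$, $r\neq r'$, and $\epsilon\in(0,1)$. There are $c>0$ and $n_0$ such that, for all $n\geq n_0$ and all $m$, the Gibbs measures on $\Gamma_{n+m}$ satisfy
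\[
\E\Big[\mu_{\beta_{n,r}}\otimes\mu_{\beta_{n,r'}}\big(O([p],[q])\geq\epsilon b^m\big)\Big]\leq2e^{-cb^m}.
\]
\end{theorem}

The two temperatures here differ by a relative amount of order $1/n$. Even so, a bounded number of generations beyond the critical length suffices to separate the polymers.

\section{Further discussion}

Temperature chaos was first observed in renormalization studies of spin glasses on hierarchical graphs~\cite{MBK}, and Bray and Moore~\cite{BM} gave the scaling argument for it. For polymers, the prediction of~\cite{FH} was examined by non-rigorous and numerical methods in~\cite{SY,dSB}. Among rigorous results for other models, chaos holds for generic even mixed $p$-spin models~\cite{Panchenko}, and it fails for the two-dimensional Gaussian free field~\cite{PZ}.

\textit{Disorder chaos}, in which independent noise is added to the environment, is much better understood. Chatterjee~\cite{Chatterjee} showed that for Gaussian models it is equivalent to \textit{superconcentration}, which here means $\sigma_n=o(\sqrt n)$. Ganguly and Hammond~\cite{GH} found its onset in Brownian last passage percolation. These arguments rely on the added randomness, and a change of temperature adds none. Ganguly, Ginsburg, and Himwich~\cite{GGH} have recently studied temperature chaos for polymers in the $(1+1)$-dimensional KPZ setting. To our knowledge, their work concerns the free energy of the continuum model, and no proof of overlap chaos was available for a lattice polymer at two fixed temperatures.

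Our argument rests on the fact that the occupation probabilities of the two polymers are the gradients of $G_n(\beta)$ and $G_n(\beta')$ with respect to the disorder. Their pairing through a local antisymmetric matrix can be integrated by parts, in the spirit of the div--curl lemma of Murat and Tartar. This turns it into the covariance of $G_n(\beta')$ with a divergence. The first variable has variance $o(n)$ by superconcentration, and we show that the second has variance $O(n)$ by convexity. The pairing is therefore $o(n)$. For a suitable matrix, however, the pairing is the difference between the energies that the two polymers collect while they are close, and the colder polymer collects strictly more per step.

The supporting lemmas use established ideas. Superconcentration comes from the averaging trick of Benjamini, Kalai, and Schramm~\cite{BKS} and a binary encoding as in~\cite{DHS}; see~\cite{AZ} for polymers. Strict convexity of the free energy is proved along the lines of~\cite{CPV,LM}. We include proofs to cover our hypotheses.

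We do not treat discrete disorder, and we do not prove that the two free energies decorrelate. On $\Z^{1+d}$ we do not reach the Fisher--Huse scale of Theorem~\ref{ThmOnset}.

\section{Notation and organization}

\noindent\textbf{Notation:} Constants $c,C>0$ may change between lines. In the lattice proofs they may depend on $d$, the disorder law, and the temperatures, but not on $n$, $R$, $\ell$, or $\varepsilon$. We write $\mu_\beta(x)$ for the probability that the path visits the space-time site $x$. Thus $\mu_\beta(x)=\partial G_n(\beta)/\partial\omega_x$, a.e.\ when $\beta=\infty$.

\smallskip
\noindent\textbf{Organization:}
\begin{itemize}
\item Section~\ref{SecProof} states the div--curl inequality and three lemmas, and deduces Theorems~\ref{ThmMain} and~\ref{ThmRate}.
\item Section~\ref{SecDivCurl} proves the inequality, and Section~\ref{SecLemmas} proves the lemmas.
\item Section~\ref{SecHier} proves Theorems~\ref{ThmOnset}--\ref{ThmWindow}.
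\end{itemize}

\section{Chaos on the rectangular lattice}\label{SecProof}

\subsection{A div--curl inequality}

Let $\mathcal X$ be a finite set partitioned into $n$ \textit{layers}. Consider a finite family of subsets $p\subset\mathcal X$, each meeting every layer at most once, together with constants $c_p\in\R$. For $\beta\in(0,\infty)$ and $\omega\in\R^{\mathcal X}$, put
\[
G(\omega):=\frac1\beta\log\sum_p\exp\Big\{\beta\Big(c_p+\sum_{x\in p}\omega_x\Big)\Big\}.
\]
Let $\chi_{xy}\in[0,1]$ be symmetric, vanish unless $x,y$ are in the same layer, and satisfy $\sum_y\chi_{xy}\leq\mathfrak m$ for some $\mathfrak m\geq1$. Let $\psi:\R\to[0,1]$ be smooth with compact support. Define the antisymmetric matrix
\begin{equation}\label{DefT}
T_{xy}:=\chi_{xy}\,\psi(\omega_x)\psi(\omega_y)\,(\omega_y-\omega_x).
\end{equation}

\begin{proposition}\label{PropDivCurl}
Let the $\omega_x$ be i.i.d.\ with finite variance and a density $\varrho$ that is smooth and positive near the support of $\psi$. Let $A\geq1$ bound $|t|$, $|\psi'(t)|$, and $|(\log\varrho)'(t)|$ on that support. For a universal constant $C$ and every Lipschitz $\Phi:\R^{\mathcal X}\to\R$,
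\[
\Big|\E\sum_{x,y}\partial_x\Phi\;T_{xy}\;\partial_yG\Big|\leq C(1+\beta)A^2\sqrt{\mathfrak mn}\,\sd(\Phi).
\]
\end{proposition}

\subsection{Three supporting lemmas}

We use Martin's bound for greedy lattice animals~\cite{Martin}. Applied to directed paths, it says that i.i.d.\ nonnegative variables $Y_x$ satisfy
\begin{equation}\label{Greedy}
\E\Big[\max_p\sum_{j=1}^nY_{(j,p_j)}\Big]\leq C_d\,n\int_0^\infty\P[Y>t]^{1/(d+1)}\,dt.
\end{equation}
The sequence $\E G_n(\beta)$ is superadditive, by Jensen's inequality applied to the endpoint law. Hence $g(\beta):=\lim_n\E G_n(\beta)/n=\sup_n\E G_n(\beta)/n$ exists. It is finite by~(\ref{Greedy}), and
\begin{equation}\label{gBounds}
0<\E G_1(\infty)\leq g(\infty)\leq g(\beta)\leq g(\infty)+\beta^{-1}\log 2d.
\end{equation}

\begin{lemma}\label{LemSuper}
For each $\beta\in(0,\infty]$, $\sigma_n(\beta)=o(\sqrt n)$.
\end{lemma}

\begin{lemma}\label{LemStrict}
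The function $f(\beta):=\beta g(\beta)$ is strictly convex on $(0,\infty)$.
\end{lemma}

Given $1\leq\ell\leq n$, cut $[0,n]$ at times $0=t_0<t_1<\cdots<t_k=n$ into blocks of lengths $\ell_i:=t_i-t_{i-1}$, all equal to $\ell$ except for a possibly shorter last one. The \textit{skeleton} of $p$ is $z=(p_{t_i})_i$. Let $G_i(\beta;z)$ be the free energy of the paths crossing block $i$ from $z_{i-1}$ to $z_i$, with the starting site omitted from the energy.

\begin{lemma}\label{LemSkel}
For each $\beta\in(0,\infty]$,
\[
\E\Big[\max_z\sum_i\big(G_i(\beta;z)-\ell_ig(\beta)\big)_+\Big]+\E\Big\langle\sum_i\big|G_i(\beta;z)-\ell_ig(\beta)\big|\Big\rangle_\beta\leq Cn\ell^{-1/3}.
\]
\end{lemma}

\subsection{Proof of Theorems~\ref{ThmMain} and~\ref{ThmRate}}

\begin{proof}
Fix $1\leq R\leq n$ and let $\chi(z):=\min\{1,(2-|z|_1/R)_+\}$. We will bound from both sides the quantity
\[
S:=\E\Big\langle\sum_{j=1}^n\chi(p_j-q_j)\big(\omega_{(j,q_j)}-\omega_{(j,p_j)}\big)\Big\rangle_{\beta,\beta'},
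\]
in which $p$ has law $\mu_\beta$ and $q$ has law $\mu_{\beta'}$.

\medskip\noindent\textbf{(a) The colder polymer has more energy per block:} Choose $\beta_1\in(\beta,\beta')$ and define
\[
a:=\frac{f(\beta_1)-f(\beta)}{\beta_1-\beta},\qquad a':=\frac{f(\beta')-f(\beta_1)}{\beta'-\beta_1},
\]
with $a':=g(\infty)$ if $\beta'=\infty$. By~(\ref{gBounds}), this last value is the limit of the chord slopes. Lemma~\ref{LemStrict} thus gives $a<a'$ in both cases.

Take $\ell:=\lceil R^{3/4}\rceil$. Let $e_i(\beta;z)$ be the $\mu_\beta$-mean of the energy in block $i$ given the skeleton $z$. It is the derivative of the convex function $\beta\mapsto\beta G_i(\beta;z)$, so
\[
e_i(\beta;z)\leq\frac{\beta_1G_i(\beta_1;z)-\beta G_i(\beta;z)}{\beta_1-\beta},\qquad
e_i(\beta';z)\geq\frac{\beta'G_i(\beta';z)-\beta_1G_i(\beta_1;z)}{\beta'-\beta_1}.
\]
For $\beta'=\infty$ we use $e_i(\infty;z)=G_i(\infty;z)$ instead of the second inequality. Apply the first bound of Lemma~\ref{LemSkel} at $\beta_1$ and the second at $\beta$ and $\beta'$. This gives
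\begin{equation}\label{Energy}
\E\Big\langle\sum_i\big(e_i(\beta;z)-a\ell_i\big)_+\Big\rangle_\beta+\E\Big\langle\sum_i\big(a'\ell_i-e_i(\beta';z)\big)_+\Big\rangle_{\beta'}\leq Cn\ell^{-1/3}.
\end{equation}

\medskip\noindent\textbf{(b) Lower bound on $S$:} Within block $i$, the factor $\chi(p_j-q_j)$ differs from $\chi_i:=\chi(p_{t_i}-q_{t_i})$ by at most $2\ell/R$. By~(\ref{Greedy}), replacing it with $\chi_i$ changes $S$ by at most $Cn\ell/R$. Since $\chi_i\in[0,1]$ depends only on the two skeletons, we can condition on them and use~(\ref{Energy}) to get
\[
S\geq(a'-a)\,\E\Big\langle\sum_i\ell_i\chi_i\Big\rangle_{\beta,\beta'}-Cn\big(\ell^{-1/3}+\ell/R\big).
\]
Also $\sum_i\ell_i\chi_i\geq N_n^R-2n\ell/R$. Therefore
\begin{equation}\label{Lower}
S\geq(a'-a)\,\E\langle N_n^R\rangle_{\beta,\beta'}-CnR^{-1/4}.
\end{equation}

\medskip\noindent\textbf{(c) Upper bound on $S$:} Fix $\varepsilon\in(0,1)$. The density $\varrho$ of $\omega$ is lower semicontinuous, so there is a smooth compactly supported $\varrho_0$ with $0\leq\varrho_0\leq\varrho$ and $\int\varrho_0>1-\varepsilon$. Choose a smooth $\psi:\R\to[0,1]$, compactly supported in $\{\varrho_0>0\}$, with $\int_{\{\psi=1\}}\varrho_0\geq1-\varepsilon$. Let $A=A(\varepsilon)$ be the constant of Proposition~\ref{PropDivCurl} for $\varrho_0$ and $\psi$.

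Independently declare each site $x$ \textit{active} with probability $\varrho_0(\omega_x)/\varrho(\omega_x)$. Put $\psi_x:=\psi(\omega_x)$ at active sites and $\psi_x:=0$ elsewhere. The \textit{bad} sites, where $\psi_x\neq1$, occur independently with probability at most $\varepsilon$. Let $S_\psi$ be defined as $S$, with the extra factor $\psi_{(j,p_j)}\psi_{(j,q_j)}$ in the $j$-th term. By Cauchy--Schwarz and~(\ref{Greedy}),
\[
|S-S_\psi|\leq4\,\E\Big[\max_p\sum_j\omega^2_{(j,p_j)}\Big]^{1/2}\,\E\Big[\max_p\#\{j:(j,p_j)\text{ is bad}\}\Big]^{1/2}\leq Cn\,\varepsilon^{1/(2d+2)}.
\]

Now condition on the set of active sites and on the weights of the inactive ones. The active weights are then i.i.d.\ with density proportional to $\varrho_0$. Let $\mathcal X$ be the set of reachable active sites, with the time slices as layers, and put $\chi_{(j,z),(j,z')}:=\chi(z-z')$, so that we may take $\mathfrak m=CR^d$. With $T$ as in~(\ref{DefT}),
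\[
S_\psi=\E\sum_{x,y}\mu_\beta(x)\,T_{xy}\,\mu_{\beta'}(y).
\]
Apply Proposition~\ref{PropDivCurl} conditionally, with $G=G_n(\beta)$ and $\Phi=G_n(\beta')$. The conditional standard deviation of $\Phi$ has mean at most $\sigma_n(\beta')$, so $|S_\psi|\leq CA^2R^{d/2}\sqrt n\,\sigma_n(\beta')$. If $\beta'<\infty$, the roles of $\beta$ and $\beta'$ can be exchanged in this step.

\medskip\noindent\textbf{(d) Conclusion:} Combining (c) with~(\ref{Lower}) yields
\begin{equation}\label{Master}
\frac1n\E\langle N_n^R\rangle_{\beta,\beta'}\leq C\Big(R^{-1/4}+\varepsilon^{1/(2d+2)}+A(\varepsilon)^2R^{d/2}\frac{\sigma_n(\beta')}{\sqrt n}\Big).
\end{equation}
Let $n\to\infty$ using Lemma~\ref{LemSuper}, then $\varepsilon\to0$, and then $R\to\infty$. Since $N_n^R$ is nondecreasing in $R$, this proves Theorem~\ref{ThmMain}.

For the four laws of Theorem~\ref{ThmRate}, the density is smooth and positive on the interior of its support. We can then make every site active and take $\psi=1$ on an interval of probability $1-\varepsilon$, with $A(\varepsilon)\leq C/\varepsilon$. We may assume $x_n<1$. The choices $R=x_n^{-1/(2d)}$ and $\varepsilon=x_n^{1/8}$ in~(\ref{Master}) give the stated bound.
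\end{proof}

\section{Proof of Proposition~\ref{PropDivCurl}}\label{SecDivCurl}

\begin{proof}
Define the vector field $V:=T\nabla G$ and the operators $\mathcal D_x:=\partial_x+(\log\varrho)'(\omega_x)$, and put $\dv V:=\sum_x\mathcal D_xV_x$. The component $V_x$ is smooth and vanishes unless $\omega_x\in\operatorname{supp}\psi$, so integration by parts has no boundary terms. It gives $\E[\dv V]=0$ and $\E[\nabla\Phi\cdot V]=-\E[\Phi\dv V]$. By Cauchy--Schwarz, it suffices to prove that
\begin{equation}\label{Goal}
\E\big[(\dv V)^2\big]\leq C(1+\beta)^2A^4\,\mathfrak mn.
\end{equation}

\medskip\noindent\textbf{(a) Reduction to a trace:} For $x\neq z$, the operators $\partial_x$ and $\mathcal D_z$ commute. As in the isometry for the Skorokhod integral, two integrations by parts give
\[
\E[\mathcal D_xV_x\,\mathcal D_zV_z]=-\E[V_x\,\mathcal D_z\partial_xV_z]=\E[\partial_zV_x\,\partial_xV_z].
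\]
Writing $\nabla V$ for the matrix $(\partial_zV_x)_{x,z}$, we obtain
\begin{equation}\label{Isometry}
\E\big[(\dv V)^2\big]\leq\E\tr\big((\nabla V)^2\big)+\sum_x\E\big[(\mathcal D_xV_x)^2\big].
\end{equation}
Let $\mathcal H$ be the Hessian of $G$ and $\mu(y):=\partial_yG$. Then $\nabla V=T\mathcal H+B$, where $B_{xz}:=\sum_y(\partial_zT_{xy})\mu(y)$. Hence
\[
\tr\big((\nabla V)^2\big)=\tr(T\mathcal HT\mathcal H)+2\tr(\mathcal HBT)+\tr(B^2).
\]

\medskip\noindent\textbf{(b) The long-range term has a sign:} Since $G$ is convex, $\mathcal H$ has a symmetric square root. The matrix $M:=\mathcal H^{1/2}T\mathcal H^{1/2}$ is antisymmetric, and so
\[
\tr(T\mathcal HT\mathcal H)=\tr(M^2)=-\tr(M^{\mathsf T}M)\leq0.
\]

\medskip\noindent\textbf{(c) The other terms are local:} The number $\mu(y)$ is the Gibbs probability that $y\in p$, so $\mu$ has mass at most one on each layer. For $y,z$ in the same layer, $\mathcal H_{yz}=\beta\big(\mu(y)1_{y=z}-\mu(y)\mu(z)\big)$. Thus
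\begin{equation}\label{HLayer}
\sum_{z\text{ in the layer of }y}|\mathcal H_{yz}|\leq2\beta\mu(y).
\end{equation}
Put $\nu(x):=\sum_y\chi_{xy}\mu(y)$. Then $\nu\leq1$ and $\sum_x\nu(x)\leq\mathfrak mn$. The entry $T_{xy}$ depends only on $\omega_x,\omega_y$, is bounded by $2A\chi_{xy}$, and has partial derivatives bounded by $3A^2\chi_{xy}$. Consequently
\[
|V_x|\leq2A\nu(x),\qquad\sum_z|B_{xz}|\leq6A^2\nu(x),\qquad\tr(B^2)\leq\sum_{x,z}B_{xz}^2\leq36A^4\mathfrak mn.
\]
The matrices $B$ and $T$ are block diagonal with respect to the layers. So is $BT$, and its entries are bounded by $12A^3$. By~(\ref{HLayer}), $|\tr(\mathcal HBT)|\leq24\beta A^3n$. Finally,
\[
|\mathcal D_xV_x|\leq|(T\mathcal H)_{xx}|+|B_{xx}|+A|V_x|\leq4\beta A\mu(x)+8A^2\nu(x),
\]
and the squares of these bounds sum to at most $C(\beta^2A^2+A^4\mathfrak m)n$. Inserting all of this into~(\ref{Isometry}) proves~(\ref{Goal}).
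\end{proof}

\section{The three supporting lemmas}\label{SecLemmas}

\subsection{Two variance estimates}

\begin{lemma}\label{LemConc}
For $\beta\in(0,\infty]$ and $|\theta|\leq c/\log2n$, we have $\E e^{\theta(G_n-\E G_n)}\leq\exp\{C\theta^2n\log^22n\}$. In particular, $\|G_n-\E G_n\|_4\leq C\sqrt n\log2n$. Moreover, $\E G_n-\E G_{n-1}\leq C\log2n$.
\end{lemma}

\begin{proof}
Let $M_j$ be the maximum of $|\omega_x|$ over the at most $(2n+1)^d$ reachable sites at time $j$. By~(\ref{Assump}) and Jensen's inequality, $\E\exp\{cM_j/\log2n\}\leq2$. Reveal the time slices in order. The $j$-th martingale increment of $G_n$ is bounded by $M_j+\E M_j$, which is independent of the past. Its conditional moment generating function is thus at most $1+C\theta^2\log^22n$. The last claim follows from $G_n\leq G_{n-1}+M_n+\beta^{-1}\log2d$.
\end{proof}

For the next lemma, let $F$ be a convex, coordinatewise nondecreasing, Lipschitz function of finitely many i.i.d.\ variables $X_x\in L^2$, with subgradient $(\pi_x)$. Represent $X_x$ as the quantile function of a uniform variable, and fix $k\geq1$. For $1\leq i\leq k$, let $X_x^{(i)}$ be the result of flipping the $i$-th binary digit of this uniform variable. Let $X_x^{(0)}$ be the result of resampling all digits after the $k$-th. Put $\Delta_{x,i}:=|X_x-X_x^{(i)}|$. Note that $\Delta_{x,0}\to0$ in probability as $k\to\infty$.

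\begin{lemma}\label{LemDigits}
For every $K\geq1$,
\[
\Var F\leq\sum_x\|\pi_x\Delta_{x,0}\|_2^2+\sum_{i=1}^k\sum_x\Big(K^{-1}\|\pi_x\Delta_{x,i}\|_2^2+2^K\|\pi_x\Delta_{x,i}\|_{3/2}^2\Big).
\]
\end{lemma}

\begin{proof}
Let $F^{x,i}$ be the value of $F$ when $X_x$ is replaced by $X_x^{(i)}$. The pair $(F,F^{x,i})$ is exchangeable, and $(F-F^{x,i})_+\leq\pi_x\Delta_{x,i}$ by convexity. Let $h$ be the conditional expectation of $F$ given the first $k$ digits at all $x$. By the Efron--Stein inequality, the first sum bounds $\E[(F-h)^2]$.

The function $h$ is defined on a discrete cube, and its discrete derivatives satisfy $\|\partial_{x,i}h\|_u\leq\|\pi_x\Delta_{x,i}\|_u$ for $u\geq1$. In terms of its Fourier--Walsh coefficients,
\[
\Var h\leq K^{-1}\sum_U|U|\,\widehat h(U)^2+2^K\sum_U|U|\,2^{1-|U|}\,\widehat h(U)^2.
\]
The first sum equals $\sum_{x,i}\|\partial_{x,i}h\|_2^2$. The second is at most $\sum_{x,i}\|\partial_{x,i}h\|_{3/2}^2$ by Bonami's hypercontractive inequality~\cite{ODonnell}.
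\end{proof}

\subsection{Proof of Lemma~\ref{LemSuper}}

\begin{proof}
Let $m:=\lceil n^{1/4}\rceil$. For $0\leq i<m$, let $G^i$ be the free energy of the paths started at $2i\mathbf e_1$, and let $F$ be the average of the $G^i$.

We first compare $F$ with $G^0=G_n$. Both starting points $0$ and $2i\mathbf e_1$ reach $(i,i\mathbf e_1)$ by a straight path. So each of $G^0$ and $G^i$ is at least the free energy from that site plus a sum of $i$ weights. In each case the nonnegative difference has mean $\E G_n-\E G_{n-i}$. Lemma~\ref{LemConc} thus gives $\|G^i-G^0\|_1\leq Cm\log2n$ and $\|G^i-G^0\|_4\leq C\sqrt n\log2n$. By interpolation, $\|F-G_n\|_2\leq Cn^{5/12}\log2n$.

It remains to show that $\Var F=o(n)$. The gradient $\pi$ of $F$ is an average of occupation probabilities. Hence $0\leq\pi_x\leq1$ and $\sum_x\pi_x=n$, and $\E\pi_x\leq1/m$ by translation invariance. By~(\ref{Greedy}),
\[
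\sum_x\|\pi_x\Delta_{x,i}\|_2^2\leq Cn\int_0^\infty\P[\Delta_{x,i}^2>t]^{1/(d+1)}\,dt.
\]
Since $\P[\Delta_{x,i}^2>t]\leq2\P[|\omega|>\sqrt t/2]$, the integral is bounded uniformly in $i$ and $k$. For $i=0$ it equals some $\varepsilon_k$ that tends to zero as $k\to\infty$. By H\"older's inequality,
\[
\|\pi_x\Delta_{x,i}\|_{3/2}^2\leq\|\pi_x\|_{5/3}^2\|\Delta_{x,i}\|_{15}^2\leq C(\E\pi_x)^{6/5}\leq Cm^{-1/5}\,\E\pi_x.
\]
Lemma~\ref{LemDigits} now gives $\Var F\leq Cn\big(\varepsilon_k+k/K+k2^Km^{-1/5}\big)$. Let $n$, $K$, and $k$ tend to infinity in this order.
\end{proof}

\subsection{Proof of Lemma~\ref{LemStrict}}

\begin{proof}
The function $f$ is the limit of $f_n(\beta):=\beta\,\E G_n(\beta)/n$, and $f_n''=\E[\Var_{\mu_\beta}(H)]/n$. It suffices to bound $f_n''$ from below on each compact interval, uniformly for large $n$.

Call $j\in\{1,\ldots,n-1\}$ a \textit{turn} of $p$ if $p_{j+1}-p_j\neq p_j-p_{j-1}$. For large $n$, there are at most $e^{hn}$ paths with fewer than $2\varepsilon n$ turns, where $h\to0$ as $\varepsilon\to0$. For small $\varepsilon$, a Chernoff bound shows that with probability tending to one they all have energy below $ng(\infty)/4$. On the other hand, $\max_pH(p)\geq ng(\infty)/2$ with probability tending to one, by Lemma~\ref{LemConc}. For small enough $\varepsilon$, the $\mu_\beta$-mass of these paths therefore tends to zero in probability, uniformly on the interval.

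Call a site $(j-1,z)$ \textit{regular} if the weights at its $2d$ successors lie in $[-K,K]$ and are pairwise at least $1/K$ apart. Along a fixed path these events are independent, and their probability tends to one as $K\to\infty$. For large $K$, a union bound shows that with probability tending to one no path contains more than $\varepsilon n$ irregular sites. Thus the mean number of turns $j$ for which $(j-1,p_{j-1})$ is regular is at least $\varepsilon n/2$ for large $n$.

Condition $\mu_\beta$ on the positions at all times of one parity. The other positions become independent. Whether one of the remaining times is a turn is determined by the conditioning, and a turn admits at least two positions. If the preceding site is regular, it contributes at least some $c>0$ to the conditional variance of $H$. Averaging over the two parities gives $f_n''\geq c\varepsilon/4$.
\end{proof}

\subsection{Proof of Lemma~\ref{LemSkel}}

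\begin{proof}
We suppress $\beta$. There are $k\leq2n/\ell$ blocks and at most $(2\ell+1)^{dk}$ skeletons. For fixed $z$, the $G_i(z)$ are bounded above by independent copies of the $G_{\ell_i}$. With $\theta:=c/(\sqrt\ell\log2\ell)$, Lemma~\ref{LemConc} gives $\E\exp\{\theta(G_{\ell_i}-\E G_{\ell_i})_+\}\leq C$. Bounding a maximum of exponentials by their sum, we get
\begin{equation}\label{Excess}
\E\Big[\max_z\sum_i\big(G_i(z)-\E G_{\ell_i}\big)_+\Big]\leq\frac k\theta\log\big(C(2\ell+1)^d\big)\leq Cn\ell^{-1/3}.
\end{equation}
This proves the first bound, because $\E G_{\ell_i}\leq\ell_ig$.

For finite $\beta$, we have $\sum_iG_i(z)=G_n+\beta^{-1}\log\mu_\beta(z)$, and the entropy of the skeleton is at most $dk\log(2\ell+1)$. For $\beta=\infty$, the skeleton of the maximizer has $\sum_iG_i(z)=G_n$. In both cases
\begin{equation}\label{Deficit}
\E\Big\langle\sum_iG_i(z)\Big\rangle\geq\E G_n-Cn\ell^{-1/3}.
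\end{equation}
Combining~(\ref{Excess}) with~(\ref{Deficit}) and letting $n\to\infty$ shows that $\E G_\ell\geq\ell g-C\ell^{2/3}$ for every $\ell$. So the right side of~(\ref{Deficit}) is at least $ng-Cn\ell^{-1/3}$. The second bound now follows from the first and the identity $|u|=2u_+-u$.
\end{proof}

\section{The hierarchical model}\label{SecHier}

We will repeatedly use the following observation. Suppose that a piece of $D_n$, which a path either crosses or avoids, has partition function $Z$. Let $\pi$ be the Gibbs probability of crossing it, and let $\pi^0$ be this probability when $Z$ is replaced by $1$. Then $\pi^0$ does not depend on the weights in the piece, and
\begin{equation}\label{Finite}
\pi^0\min(1,Z)\leq\pi=\frac{\pi^0Z}{1-\pi^0+\pi^0Z}\leq\pi^0\max(1,Z).
\end{equation}

\begin{lemma}\label{LemSuperD}
If $X$ is admissible, then $F_n:=\log\sum_{p\in\Gamma_n}\exp\sum_{e\in p}X_e$ has variance $o(s^n)$.
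\end{lemma}

\begin{proof}
By symmetry, each of the $(bs)^n$ edges has $\E\pi_e=b^{-n}$. By~(\ref{Finite}), for $u\in\{3/2,2\}$,
\[
\E\big[(\pi_e\Delta_{e,i})^u\big]\leq Cb^{-n}\,\E\big[(1+e^{X_e})\Delta_{e,i}^u\big]\leq Cb^{-n}\|\Delta_{e,i}\|_4^u.
\]
The norms on the right are bounded, and $\varepsilon_k:=\|\Delta_{e,0}\|_4^2\to0$ as $k\to\infty$. Lemma~\ref{LemDigits} gives $\Var F_n\leq Cs^n\big(\varepsilon_k+k/K+k2^Kb^{-n/3}\big)$, and we conclude as before.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmOnset}}

\begin{proof}
Lemma~\ref{LemSuperD} shows that $\delta_n(\beta)\to0$.

\medskip\noindent\textbf{Part (i):} We have $\partial_\beta G_n=(\langle H\rangle_\beta-G_n)/\beta$, and $\Var G_n\leq s^n$ by the Gaussian Poincar\'e inequality. It thus suffices to show that $\Var\langle H\rangle_\beta\leq s^n$.

This variance is at most that of $H(p)$ under the joint law of $(\omega,p)$ with $p\sim\mu_\beta$. Permutations of the branches at all levels act transitively on $\Gamma_n$, so the conditional law of $H(p)$ given $p$ does not depend on $p$. Given $p$, the density of $\omega$ is proportional to $\exp\{-|\omega|^2/2+\beta H(p)-\beta G_n\}$. Since $G_n$ is convex and $H(p)$ is linear in $\omega$, the Brascamp--Lieb inequality~\cite{BL} bounds the conditional variance of $H(p)$ by $|\nabla H(p)|^2=s^n$.

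\medskip\noindent\textbf{Part (ii):} Regard $G_n$ as a function of the branch sums in the cells of the last generation, which are i.i.d.\ $\mathcal N(0,s)$. They fall into $s^{n-1}$ layers according to their position along the path. Let $\chi_{xy}=1$ when $x,y$ belong to the same cell and $\chi_{xy}=0$ otherwise, and fix a $\psi$ that equals $1$ on $[-2,2]$. Proposition~\ref{PropDivCurl}, with $G=G_n(\beta')$ and $\Phi=G_n(\beta)$, gives
\[
\Big|\sum_{\text{cells}}\E[\pi\pi'Q]\Big|\leq Cs^{n/2}\sigma_n(\beta),\qquad Q:=\sum_{i,k=1}^b\nu_i\nu'_k\,\psi(a_i)\psi(a_k)(a_k-a_i).
\]
Here $\pi,\pi'$ are the probabilities of crossing the cell at $\beta,\beta'$, the $a_i$ are its branch sums, and $\nu_i\propto e^{\beta a_i}$, $\nu_i'\propto e^{\beta'a_i}$ are probability vectors. With $\delta:=\beta'-\beta$, symmetrization yields
\[
Q=\frac12\sum_{i,k}\nu_k\nu_i'\,\psi(a_i)\psi(a_k)\,(a_k-a_i)\big(e^{\delta(a_k-a_i)}-1\big).
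\]
Thus $Q/\delta\geq0$ always, and $Q/\delta\geq c$ when all $|a_i|\leq2$ and $a_1-a_2\geq1$. Two uses of~(\ref{Finite}) give $\E[\pi\pi'Q]/\delta\geq c\,\E[\pi^0\pi'^0]\geq c\,\E[\pi\pi']$. Since $\langle O\rangle_{\beta,\beta'}\leq s\sum_{\text{cells}}\pi\pi'$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmPair}}

Write $o_n:=s^{-n}\E[\mu\otimes\mu'(O)]$ for the mean overlap fraction on $D_n$. The first lemma is a finite-size criterion.

\begin{lemma}\label{LemCriterion}
For $\epsilon\in(0,1)$ there is a $\lambda>0$, depending only on $\epsilon$ and $b$, with the following property. For any law of $(X,X')$, if $o_k\leq\lambda$ for some $k$, then $\E[\mu\otimes\mu'(O\geq\epsilon s^n)]\leq2\exp\{-\epsilon^2s^{n-k}/2\}$ for all $n$.
\end{lemma}

\begin{proof}
The bound is trivial for $n<k$. Otherwise, view $D_n$ as $D_{n-k}$ with a copy of $D_k$ on each edge, and put $N:=s^{n-k}$. Call a copy bad if the quenched mean overlap within it exceeds $\epsilon s^k/4$. Copies are bad independently, with probability at most $4\lambda/\epsilon$. The probability that some coarse path crosses at least $\epsilon N/4$ bad copies is at most $(2b)^N(4\lambda/\epsilon)^{\epsilon N/4}$, which is below $e^{-N}$ for small $\lambda$.

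Outside this event, condition on both coarse paths. Then $O$ is a sum of at most $N$ independent terms in $[0,s^k]$, with total mean at most $\epsilon s^n/2$. Hoeffding's inequality completes the proof.
\end{proof}

The second lemma is a standard fact about Pexider's equation.

\begin{lemma}\label{LemPexider}
Let $(U_i,U_i')$, $i=1,2$, be i.i.d.\ pairs, where the law of $U_1$ is equivalent to Lebesgue measure on an interval $I$. If $U_1'+U_2'$ is a.s.\ a measurable function of $U_1+U_2$, then $U_1'$ is a.s.\ an affine function of $U_1$.
\end{lemma}

\begin{proof}
Freezing the second pair shows that $U_1'=h(U_1)$ a.s.\ for some $h$. For $\tau\in\R$ and $\phi:=e^{\mathrm i\tau h}$, the product $\phi(x)\phi(y)$ is a.e.\ a function of $x+y$ on $I^2$. Hence $\phi'\otimes\phi=\phi\otimes\phi'$ as distributions, which forces $\phi'$ to be a multiple of $\phi$. So $\tau h$ agrees a.e.\ with an affine function modulo $2\pi$. Comparing $\tau=1$ with $\tau=\sqrt2$ shows that $h$ is affine a.e.
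\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmPair}]
Assume that $X-X'$ is not constant. By Lemma~\ref{LemCriterion}, it suffices to show that $o_n\to0$. Let $F_n,F_n'$ be the two log-partition functions, and let $(Y,Y'):=(F_1,F_1')$.

\medskip\noindent\textbf{(a) Neither of $Y,Y'$ determines the other:} Suppose that $Y'$ is a.s.\ a function of $Y$. Let $S_i,S_i'$ be the branch sums on $D_1$. Freezing all but two edges of one branch, Lemma~\ref{LemPexider} shows that $X'=\alpha X+\gamma$ for constants $\alpha,\gamma$. Freezing all but two branches, it shows that $e^{S_1'}=e^{\alpha S_1+s\gamma}$ is an affine function of $e^{S_1}$. Hence $\alpha\in\{0,1\}$. The first value makes $X'$ constant and the second makes $X-X'$ constant, so both are excluded. The same argument applies with $Y$ and $Y'$ exchanged.

\medskip\noindent\textbf{(b) Signs that each polymer sees separately:} View $D_n$ as $D_{n-1}$ with i.i.d.\ edge weights distributed as $(Y,Y')$. Let $\zeta$ range over the last-generation branches of $D_{n-1}$. On the first edge of $\zeta$, sample $Y'$, then draw two conditionally independent values of $Y$ and order them as $Y^-\leq Y^+$. Choose between them with a fair sign $u_\zeta$. On the second edge, do the same with the roles of $Y$ and $Y'$ reversed, using a fair sign $v_\zeta$. This procedure produces the correct law.

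Let $\mathcal R$ be the $\sigma$-algebra generated by everything except the signs. Given $\mathcal R$, the variable $F_n$ depends only on $u$, and $F_n'$ depends only on $v$. Write $\partial_{u_\zeta}$ for half the difference between the values at $u_\zeta=1$ and $u_\zeta=-1$. Conditional independence, Cauchy--Schwarz, and Bessel's inequality give
\begin{equation}\label{Bessel}
\sum_\zeta\E\big[\partial_{u_\zeta}F_n\,\partial_{v_\zeta}F_n'\big]=\sum_\zeta\E\Big[\E[u_\zeta F_n\,|\,\mathcal R]\;\E[v_\zeta F_n'\,|\,\mathcal R]\Big]\leq\sd(F_n)\sd(F_n').
\end{equation}

\medskip\noindent\textbf{(c) Comparison with the overlap:} Let $Z^-$ be the partition function of $\zeta$ when $u_\zeta=-1$. By~(\ref{Finite}),
\[
\partial_{u_\zeta}F_n\geq\tfrac12(Y^+-Y^-)\min(1,Z^-)\,\pi^0_\zeta,
\]
and similarly for $\partial_{v_\zeta}F_n'$. By (a), the gaps on the two edges are simultaneously positive with positive probability. Therefore
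\[
\E\big[\partial_{u_\zeta}F_n\,\partial_{v_\zeta}F_n'\big]\geq c\,\E[\pi_\zeta^0\pi_\zeta'^0]\geq c\,\E[\pi_\zeta\pi_\zeta'],
\]
where the last step uses~(\ref{Finite}) and $\E[e^{2X}+e^{2X'}]<\infty$. Each $\zeta$ carries $s^2$ edges of a path in $D_n$. So~(\ref{Bessel}) gives $s^no_n\leq C\sd(F_n)\sd(F_n')$, which is $o(s^n)$ by Lemma~\ref{LemSuperD}.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmWindow}}

\begin{proof}
\noindent\textbf{(a) The variable $\log\mathbf W_r$ is admissible:} Since $\log W_n(\beta)$ is a convex function of Gaussian variables, its distribution function is log-concave by Pr\'ekopa's theorem~\cite{Prekopa}. This property passes to the limit, so $\Lambda(x):=\log\P[\mathbf W_r\leq e^x]$ is concave. It is also nondecreasing and nonconstant, with limit zero at $+\infty$.

It follows that $\Lambda$ tends to $-\infty$ at least linearly as $x\to-\infty$. Thus $\mathbf W_r>0$ a.s., and $\log\mathbf W_r$ has an exponential lower tail. Together with (I), this gives the moment conditions. It also follows that $\log\mathbf W_r$ has a positive density on the interior of its support, and that its only possible singular part is an atom at the left endpoint. Let $w_r$ be the mass of that atom. By (III), $w_{r+1}=w_r^{b^2}$. If $w_r>0$, then $w_{r-k}\to1$ as $k\to\infty$, which contradicts (II).

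\medskip\noindent\textbf{(b) Compactness:} The coarse paths $[p],[q]$ are polymers on $D_m$ whose edge weights are i.i.d.\ copies of
\[
(X_n,X_n'):=\big(\log W_n(\beta_{n,r}),\,\log W_n(\beta_{n,r'})\big).
\]
Let $o_k(n)$ be the mean overlap fraction on $D_k$ for these weights, and let $\lambda$ be as in Lemma~\ref{LemCriterion}. It suffices to find $k_0,n_0$ such that $\min_{k\leq k_0}o_k(n)\leq\lambda$ for all $n\geq n_0$.

If there are none, then there is a sequence $n_i\to\infty$ with $o_k(n_i)>\lambda$ for all $k\leq i$. By (a), the pairs $(X_n,X_n')$ are tight in $\R^2$, so we may assume that they converge along this sequence to some $(X,X')$. The quenched mean overlap on $D_k$ is a bounded continuous function of the weights, so the limit pair has $o_k\geq\lambda$ for every $k$. Its marginals are admissible. Moreover, $X-X'$ is not constant, because $e^X$ and $e^{X'}$ have equal means and different variances by (I). This contradicts Theorem~\ref{ThmPair}.
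\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AZ} K. Alexander, N. Zygouras: \emph{Subgaussian concentration and rates of convergence in directed polymers}, Electron. J. Probab. \textbf{18} (2013).
\bibitem{BC} E. Bates, S. Chatterjee: \emph{Localization in Gaussian disordered systems at low temperature}, Ann. Probab. \textbf{48} (2020).
\bibitem{BKS} I. Benjamini, G. Kalai, O. Schramm: \emph{First passage percolation has sublinear distance variance}, Ann. Probab. \textbf{31} (2003).
\bibitem{BL} H. Brascamp, E. Lieb: \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. \textbf{22} (1976).
\bibitem{BM} A. Bray, M. Moore: \emph{Chaotic nature of the spin-glass phase}, Phys. Rev. Lett. \textbf{58} (1987).
\bibitem{CSZ} F. Caravenna, R. Sun, N. Zygouras: \emph{The critical 2d stochastic heat flow}, Invent. Math. \textbf{233} (2023).
\bibitem{Chatterjee} S. Chatterjee: \emph{Superconcentration and Related Topics}, Springer (2014).
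\bibitem{Clark} J. T. Clark: \emph{Weak-disorder limit at criticality for directed polymers on hierarchical graphs}, arXiv:1908.06555.
\bibitem{Comets} F. Comets: \emph{Directed Polymers in Random Environments}, Lecture Notes in Math. \textbf{2175}, Springer (2017).
\bibitem{CPV} F. Comets, S. Popov, M. Vachkovskaia: \emph{The number of open paths in an oriented $\rho$-percolation model}, J. Stat. Phys. \textbf{131} (2008).
\bibitem{DHS} M. Damron, J. Hanson, P. Sosoe: \emph{Sublinear variance in first-passage percolation for general distributions}, Probab. Theory Related Fields \textbf{163} (2015).
\bibitem{dSB} R. da Silveira, J.-P. Bouchaud: \emph{Temperature and disorder chaos in low dimensional directed paths}, Phys. Rev. Lett. \textbf{93} (2004).
\bibitem{FH} D. Fisher, D. Huse: \emph{Directed paths in a random potential}, Phys. Rev. B \textbf{43} (1991).
\bibitem{GGH} S. Ganguly, V. Ginsburg, Z. Himwich: \emph{Temperature chaos in directed polymers}, arXiv:2607.18194.
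\bibitem{GH} S. Ganguly, A. Hammond: \emph{Stability and chaos in dynamical last passage percolation}, Commun. Amer. Math. Soc. \textbf{4} (2024).
\bibitem{LM} H. Lacoin, G. Moreno: \emph{Directed polymers on hierarchical lattices with site disorder}, Stochastic Process. Appl. \textbf{120} (2010).
\bibitem{Martin} J. B. Martin: \emph{Linear growth for greedy lattice animals}, Stochastic Process. Appl. \textbf{98} (2002).
\bibitem{MBK} S. McKay, A. N. Berker, S. Kirkpatrick: \emph{Spin-glass behavior in frustrated Ising models with chaotic renormalization-group trajectories}, Phys. Rev. Lett. \textbf{48} (1982).
\bibitem{ODonnell} R. O'Donnell: \emph{Analysis of Boolean Functions}, Cambridge University Press (2014).
\bibitem{PZ} M. Pain, O. Zindy: \emph{Two-temperatures overlap distribution for the 2D discrete Gaussian free field}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{57} (2021).
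\bibitem{Panchenko} D. Panchenko: \emph{Chaos in temperature in generic $2p$-spin models}, Comm. Math. Phys. \textbf{346} (2016).
\bibitem{Prekopa} A. Pr\'ekopa: \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973).
\bibitem{SY} M. Sales, H. Yoshino: \emph{Fragility of the free-energy landscape of a directed polymer in random media}, Phys. Rev. E \textbf{65} (2002).
\bibitem{Sepp} T. Sepp\"al\"ainen: \emph{Scaling for a one-dimensional directed polymer with boundary conditions}, Ann. Probab. \textbf{40} (2012).
\end{thebibliography}

\end{document}
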